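\documentclass[journal,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,cite}
\def\F{\mathbb{F}}
\def\PP{\mathbb{P}}
\def\CC{\mathbb{C}}
\def\cO{\mathcal{O}}
\def\bff{\mathbf{f}}
\def\bz{\mathbf{z}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{exm}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Very Free Curves on Fermat Hypersurfaces and Fano Orbifolds from Generalized Reed-Solomon Codes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Smooth Fano varieties are separably rationally connected in characteristic zero, and it is a long-standing question whether this remains true in characteristic $p$. The standard test case is the Fermat hypersurface, especially that of degree $q+1$ in $\PP^{q+1}$ with $q$ a power of $p$. We settle the question for all Fermat hypersurfaces: in every characteristic, a smooth Fermat hypersurface is separably rationally connected if and only if it is Fano. Our very free curves are explicit. They come from the identity by which Jin and Xing make generalized Reed-Solomon codes self-dual. By lifting curves of the same kind to characteristic zero, we also prove Campana's conjecture on the rational connectedness of Fano orbifolds, in its strong divisible form, for general complete intersections with general boundary and arbitrary finite multiplicities.
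\end{abstract}

\begin{IEEEkeywords}
Fermat hypersurfaces, very free curves, Fano orbifolds, generalized Reed-Solomon codes.
\end{IEEEkeywords}

\section{Introduction}

Rational curves govern much of the geometry and arithmetic of Fano varieties. Let $X$ be a smooth projective variety over an algebraically closed field $K$. A morphism $f:\PP^1\to X$ is \emph{free} if $f^*T_X$ is globally generated, and \emph{very free} if $f^*T_X$ is ample. The variety $X$ is \emph{separably rationally connected} if it carries a very free curve \cite[IV.3]{Kol}. This is the form of rational connectedness that applications in positive characteristic require, for instance to rational points over function fields \cite{dJS}. In characteristic zero every smooth Fano variety has this property \cite{Cam92,KMM}. Whether the same holds in characteristic $p$ is a question usually attributed to Koll\'ar.

The natural place to look for a counterexample is the Fermat hypersurface
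\[
X_{d,n}:\quad x_1^d+x_2^d+\dots+x_n^d=0\quad\mbox{in }\PP^{n-1}.
\]
It is smooth when $d\ne0$ in $K$, and it is then Fano exactly when $d<n$. If $d=q+1$ for a power $q$ of $p$, its Gauss map is a Frobenius map, and this prevents curves of low degree from being free. Our first aim is to decide which $X_{d,n}$ are separably rationally connected.

A related problem arises over $\CC$. Let $\sum D_j$ be a simple normal crossing divisor on $X$, and put $\Delta=\sum(1-1/m_j)D_j$ with integers $m_j\ge2$. The pair $(X,\Delta)$ is a \emph{Fano orbifold} if $-(K_X+\Delta)$ is ample. A morphism $f:\PP^1\to X$ whose image lies in no $D_j$ is an \emph{orbifold curve} if, for each $j$, every point of $f^*D_j$ has multiplicity at least $m_j$. It is \emph{divisible} if these multiplicities are multiples of $m_j$. Campana conjectured that two general points of a Fano orbifold are joined by an orbifold curve; see \cite{Cam11,CLT}. For hyperplanes in projective space, the divisible version is a question about polynomial solutions of equations such as $z_1^{m_1}+\dots+z_n^{m_n}=0$. One construction will serve for both problems.

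\subsection{Known results}

Table I lists the main earlier existence results for very free curves on hypersurfaces that are known to us. The paper \cite{STZ} also treats $d=n-1$ under further conditions on $p$. For $X_{q+1,q+2}$, Shen \cite{She} found restrictions on the degree of a very free curve, and Cheng \cite{Che} proved that the degree of a free curve has order at least $q^{3/2}$. We know of no earlier example of a free curve on this hypersurface for any $q\ge5$.

\begin{table}[h]
\caption{Known very free curves on Fano hypersurfaces of degree $d$ in $\PP^{n-1}$ in characteristic $p$}
\centering
\begin{tabular}{|c|c|c|c|c|}\hline
Hypersurface & general & smooth & Fermat & Fermat\\ \hline
Condition & $d<n$ & $d\le n-2$, $p>d$ & $d=q+1$, $n$ at least about $2d$ & $p=2$, $d=5$, $n=6$\\ \hline
Reference & \cite{Zhu,CZ,Tia} & \cite{STZ} & \cite{Con} & \cite{BDE}\\ \hline
\end{tabular}
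\end{table}

Campana's conjecture is classical for curves, and it holds for toric pairs \cite{CLT}. The closely related theorem of Keel and McKernan \cite{KM} says that the smooth locus of a log del Pezzo surface is rationally connected. The work nearest to ours is that of Chen and Zhu \cite{CZ} on general log Fano complete intersections. It corresponds to $m_j=\infty$, and so needs the stronger hypothesis that $-(K_X+\sum D_j)$ is ample.

\subsection{Our results}

\begin{thm}[Main Theorem]\label{thm:main}
Let $d\ge2$ be nonzero in $K$, and let $n\ge3$.
\begin{itemize}
\item[{\rm (i)}] $X_{d,n}$ is separably rationally connected if and only if $d<n$. In that case it has a very free curve of degree less than $d^4$ {\rm (see Theorem \ref{thm:fermat})}.
\item[{\rm (ii)}] If $K$ has characteristic $p>0$ and $q$ is a power of $p$, then $X_{q+1,q+2}$ has a very free curve of degree $q^2-q+1$ defined over $\F_{q^6}$ {\rm (see Corollary \ref{cor:q})}.
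\end{itemize}
Moreover, two general points of a complex Fano orbifold $(X,\Delta)$ of dimension at least two are joined by a divisible orbifold curve in each of the following cases.
\begin{itemize}
\item[{\rm (iii)}] $X$ is a projective space or a general complete intersection, and the $D_j$ are general hypersurface sections of any degrees {\rm (see Theorem \ref{thm:orb})}.
\item[{\rm (iv)}] $X$ is a projective space, and the $D_j$ are at most $\dim X+2$ hyperplanes in linearly general position {\rm (see Corollary \ref{cor:hyp})}.
\end{itemize}
\end{thm}

\begin{rmk}{\rm
Part (i) is a complete answer for Fermat hypersurfaces. Its main content is the range $p<d$. We do not answer Koll\'ar's question for arbitrary smooth hypersurfaces, and we prove Campana's conjecture only for the pairs in (iii) and (iv).
}\end{rmk}

\subsection*{Our techniques}

For distinct $\alpha_1,\dots,\alpha_n$, put $u_i=\prod_{j\ne i}(\alpha_i-\alpha_j)^{-1}$. Jin and Xing \cite{JX} start from the identity $\sum u_iR(\alpha_i)=0$, valid for $\deg R\le n-2$. They absorb the weights into column multipliers $v_i$ with $v_i^2=u_i$, and one of their ways to achieve this is to take the $\alpha_i$ in a subfield. Geometrically, the resulting generalized Reed-Solomon code is a linear space on the Fermat quadric.

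We take $v_i^d=u_i$ instead, and consider the curve with coordinates $v_i(s-\alpha_it)^e$. The identity puts it on $X_{d,n}$ when $de\le n-2$, which is far too restrictive. But if the $\alpha_i$ lie in the subfield $\F_Q$ and $de=Q+c$, then $(s-\alpha_it)^{de}$ is a polynomial of degree only $c+1$ in $\alpha_i$. So the identity applies with $e$ arbitrarily large. Very freeness then reduces to the fact that a nonzero polynomial of degree less than $Q$ has fewer than $Q$ roots, and the resulting inequality is the Fano condition.

Several ingredients have earlier sources. When $c=1$ our curves are images of lines under the covering $X_{Q+1,n}\to X_{d,n}$, which Shioda and Katsura \cite{SK} used to prove unirationality. The duality between powers of linear forms and multiple points is classical apolarity \cite{EI}. Our Wronskian estimate is of the kind used in \cite{BM}. Identities like \eqref{eq:binom} appear in the Waring problem for polynomials \cite{NS}. Producing complex rational curves through characteristic $p$ goes back to Mori \cite{Mor}, and specialization of the boundary to hyperplanes is used in \cite{CZ}.

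\subsection*{Organization of the paper}

Section II contains the identity, two interpolation results and a criterion for very freeness. Section III applies them, first to Fermat hypersurfaces and then to Fano orbifolds.

\section{Preliminaries}

Write $S_a$ for the space of forms of degree $a$ in $K[s,t]$. Note that $S_aS_b=S_{a+b}$ for $a,b\ge0$. Given distinct $\alpha_1,\dots,\alpha_n\in K$, we put
\[
\ell_i=s-\alpha_it,\qquad u_i=\prod_{j\ne i}(\alpha_i-\alpha_j)^{-1}.
\]
The first lemma is the identity used in \cite[Section II]{JX}.

\begin{lem}\label{lem:id}
If $R(x)$ is a polynomial of degree at most $n-2$ with coefficients in $K[s,t]$, then $\sum_{i=1}^nu_iR(\alpha_i)=0$.
\end{lem}
\begin{IEEEproof}
Compare the coefficients of $x^{n-1}$ in Lagrange's formula $R(x)=\sum_iu_iR(\alpha_i)\prod_{j\ne i}(x-\alpha_j)$.
\end{IEEEproof}

In the next three statements $K$ has characteristic $p>0$, and $Q$ is a power of $p$. To a linear functional $\theta$ on $S_{Q-1}$ we attach the polynomial
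\[
\Theta(x)=\theta\big((s-xt)^{Q-1}\big)\in K[x],
\]
where $\theta$ is applied to each coefficient of a power of $x$. Its degree is at most $Q-1$.

\begin{lem}\label{lem:dual}
The linear map $\theta\mapsto\Theta$ is injective. For $1\le b\le Q$, the functional $\theta$ vanishes on $\ell_i^{Q-b}S_{b-1}$ if and only if $(x-\alpha_i)^b$ divides $\Theta$.
\end{lem}
\begin{IEEEproof}
In characteristic $p$ we have $(A-B)^{Q-1}=(A^Q-B^Q)/(A-B)=\sum_{j=0}^{Q-1}A^{Q-1-j}B^j$. Taking $A=\ell_i$ and $B=(x-\alpha_i)t$ gives
\[
\Theta(x)=\sum_{j=0}^{Q-1}\theta\big(\ell_i^{Q-1-j}t^j\big)(x-\alpha_i)^j.
\]
The forms $\ell_i^{Q-1-j}t^j$ are a basis of $S_{Q-1}$, and those with $j<b$ are a basis of $\ell_i^{Q-b}S_{b-1}$. Both claims follow.
\end{IEEEproof}

\begin{cor}\label{cor:span}
If $1\le b\le Q$ and $nb\ge Q$, then $\sum_{i=1}^n\ell_i^{Q-b}S_{b-1}=S_{Q-1}$.
\end{cor}
\begin{IEEEproof}
If $\theta$ vanishes on the left side, then $\Theta$ is divisible by $\prod_i(x-\alpha_i)^b$, whose degree is at least $Q$. Hence $\Theta=0$, and so $\theta=0$.
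\end{IEEEproof}

For orbifolds we need a version with several equations. Fix $k\ge1$ and let
\begin{equation}\label{eq:L}
L_i(x_1,\dots,x_k)=x_1+\alpha_ix_2+\dots+\alpha_i^{k-1}x_k\qquad(1\le i\le n)
\end{equation}
be the coordinates of the Reed-Solomon encoding map.

\begin{lem}\label{lem:wr}
Put $N=p+1$. Let $e_1,\dots,e_n$ be integers with $2\le e_i\le N$ and
\[
\sum_{i=1}^ne_i>(n-k)N+n^2.
\]
Then for all $\psi_1,\dots,\psi_n\in S_{N-2}$ there exist $\phi\in S_{N-2}^k$ and $\gamma_i\in S_{e_i-2}$ such that $\psi_i=L_i(\phi)+\ell_i^{N-e_i}\gamma_i$ for every $i$.
\end{lem}
\begin{IEEEproof}
Suppose not. Then a nonzero functional $(\theta_1,\dots,\theta_n)$ on $S_{p-1}^n$ vanishes on all tuples of the stated form. Apply Lemma \ref{lem:dual} with $Q=p$. Varying $\gamma_i$ shows that $(x-\alpha_i)^{e_i-1}$ divides $\Theta_i$. Varying $\phi$ shows that
\begin{equation}\label{eq:rel}
\sum_{i=1}^n\alpha_i^j\Theta_i=0\qquad(0\le j<k).
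\end{equation}
Let $I=\{i:\Theta_i\ne0\}$, and let $w\ge1$ be the dimension of the span $V$ of the $\Theta_i$. The relations \eqref{eq:rel} among the $\Theta_i$ with $i\in I$ have a Vandermonde matrix, of rank $\min(k,|I|)$. Since $w\ge1$, this forces $|I|>k$ and $w\le|I|-k$.

Choose a basis of $V$ consisting of monic polynomials of degrees $\delta_1<\dots<\delta_w\le p-1$, and let $W$ be its Wronskian. The coefficient of $x^{\sum\delta_j-\binom w2}$ in $W$ is $\prod_{j<j'}(\delta_{j'}-\delta_j)$, which is nonzero modulo $p$. Thus $W\ne0$, and $\deg W\le wN$.

A change of basis multiplies $W$ by a nonzero constant. For $i\in I$, use a basis containing $\Theta_i$. The derivatives of $\Theta_i$ of order less than $w$ vanish at $\alpha_i$ to order at least $e_i-w$, and hence so does $W$. Therefore $\sum_{i\in I}(e_i-w)\le wN$, and
\[
\sum_{i=1}^ne_i\le wN+w|I|+(n-|I|)N\le(n-k)N+n^2.
\]
This contradicts the hypothesis.
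\end{IEEEproof}

We close this section with a standard criterion, valid in any characteristic.

\begin{lem}\label{lem:crit}
Let $d,e\ge2$ with $d\ne0$ in $K$. Suppose that $f_1,\dots,f_n\in S_e$ satisfy
\[
\sum_{i=1}^nf_i^d=0\qquad\mbox{and}\qquad\sum_{i=1}^nf_i^{d-1}S_{e-2}=S_{de-2}.
\]
Then $f=(f_1:\dots:f_n)$ is a very free curve of degree $e$ on $X_{d,n}$.
\end{lem}
\begin{IEEEproof}
By the second condition the $f_i$ have no common zero on $\PP^1$, so $f$ is a morphism to $X=X_{d,n}$ of degree $e$. Define a vector bundle $\mathcal E$ on $\PP^1$ by the exact sequence
\[
0\longrightarrow\mathcal E\longrightarrow\cO(e)^n\xrightarrow{(f_i^{d-1})}\cO(de)\longrightarrow0.
\]
By the Euler sequence and the normal bundle sequence of $X$, the bundle $f^*T_X$ is a quotient of $\mathcal E$. Since $H^1(\cO(e-2))=0$, the group $H^1(\mathcal E(-2))$ is the cokernel of $S_{e-2}^n\to S_{de-2}$, which is zero. Hence $H^1(f^*T_X(-2))=0$. So every line bundle summand of $f^*T_X$ has positive degree.
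\end{IEEEproof}

\section{Very free curves}

\subsection{Very free curves on Fermat hypersurfaces}

The hypotheses of Lemma \ref{lem:crit} are preserved when zero coordinates are appended. It is therefore enough to treat $n=d+1$.

\begin{thm}\label{thm:grs}
Let $K$ have characteristic $p>0$, with $p\nmid d$, and let $n=d+1$. Suppose that a power $Q$ of $p$ and an integer $c$ satisfy
\[
1\le c\le d-2,\qquad d\mid Q+c,\qquad Q\ge c(d^2-1).
\]
Put $e=(Q+c)/d$. Choose distinct $\alpha_1,\dots,\alpha_n\in\F_Q$, and $v_i\in K$ with $v_i^d=u_i$. Then
\[
(s:t)\longmapsto\big(v_1(s-\alpha_1t)^e:\dots:v_n(s-\alpha_nt)^e\big)
\]
is a very free curve on $X_{d,n}$.
\end{thm}
\begin{IEEEproof}
The $\alpha_i$ exist because $Q\ge d^2-1\ge n$. Put $f_i=v_i\ell_i^e$. As $\alpha_i^Q=\alpha_i$, we have
\[
\sum_{i=1}^nf_i^d=\sum_{i=1}^nu_i\ell_i^{Q+c}=\sum_{i=1}^nu_i(s^Q-\alpha_it^Q)(s-\alpha_it)^c.
\]
The polynomial $R(x)=(s^Q-xt^Q)(s-xt)^c$ has degree $c+1\le n-2$. So the sum vanishes by Lemma \ref{lem:id}.

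The bound on $Q$ says that $e\ge cd$. Put $b=e-c$. Then $1\le b\le Q$, and
\[
nb-Q=(d+1)(e-c)-(de-c)=e-cd\ge0.
\]
Since $(d-1)e=Q-b$, the form $f_i^{d-1}$ is a nonzero scalar multiple of $\ell_i^{Q-b}$. Corollary \ref{cor:span} gives $\sum_if_i^{d-1}S_{b-1}=S_{Q-1}$. Multiplying by $S_{c-1}$, we obtain $\sum_if_i^{d-1}S_{e-2}=S_{de-2}$. Now apply Lemma \ref{lem:crit}.
\end{IEEEproof}

\begin{cor}\label{cor:q}
For every power $q$ of $p$, the hypersurface $X_{q+1,q+2}$ has a very free curve of degree $q^2-q+1$ defined over $\F_{q^6}$.
\end{cor}
\begin{IEEEproof}
Take $d=q+1$, $Q=q^3$ and $c=1$. Then $Q+1=d(q^2-q+1)$ and $Q-(d^2-1)=q(q-2)(q+1)\ge0$, so Theorem \ref{thm:grs} applies. Each $u_i\in\F_{q^3}$ is a norm from $\F_{q^6}$, that is, a $(q^3+1)$th power in that field. Hence $v_i$ can be chosen in $\F_{q^6}$.
\end{IEEEproof}

\begin{exm}{\rm
In characteristic $5$, any seven distinct elements of $\F_{125}$ give a very free curve of degree $21$ on the Fermat sextic in $\PP^6$. Here very freeness comes down to the fact that a nonzero polynomial of degree at most $124$ cannot have seven roots of multiplicity $20$.
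}\end{exm}

When $p\equiv1\pmod d$, no pair $(Q,c)$ meets the conditions of Theorem \ref{thm:grs}. In that case $p>d$, and a rational normal curve suffices.

\begin{lem}\label{lem:large}
If $d\ge2$ and $K$ has characteristic zero or $p>d$, then $X_{d,d+1}$ has a very free curve of degree $d$.
\end{lem}
\begin{IEEEproof}
Let $\zeta$ be a primitive $d$th root of unity. Then
\begin{equation}\label{eq:binom}
(s^d+t^d)^d-(s^d+\zeta t^d)^d-\sum_{j=1}^{d-1}\binom dj(1-\zeta^j)(s^{d-j}t^j)^d=0,
\end{equation}
and all $d+1$ coefficients are nonzero. Absorbing them into the $d$th powers gives $f_1,\dots,f_{d+1}\in S_d$ with $\sum f_i^d=0$.

Set $s=1$ and let $U=\sum_if_i^{d-1}S_{d-2}$. By Lemma \ref{lem:crit}, it suffices to show that $t^a\in U$ for $0\le a\le d^2-2$. The monomial coordinates contribute $t^{j(d-1)+a}$ for $1\le j\le d-1$ and $0\le a\le d-2$. These are all the powers with exponent from $d-1$ to $d(d-1)-1$. Modulo their span, the other two coordinates contribute
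\[
t^a+t^{d(d-1)+a}\qquad\mbox{and}\qquad t^a+\zeta^{d-1}t^{d(d-1)+a}\qquad(0\le a\le d-2).
\]
As $\zeta^{d-1}\ne1$, the remaining powers lie in $U$ as well.
\end{IEEEproof}

\begin{thm}\label{thm:fermat}
Let $d\ge2$ be nonzero in $K$, and let $n\ge3$. If $d<n$, then $X_{d,n}$ has a very free curve of degree less than $d^4$. If $d\ge n$, it has no very free curve.
\end{thm}
\begin{IEEEproof}
For a curve $f$ of degree $e$ on $X=X_{d,n}$, the bundle $f^*T_X$ has degree $e(n-d)$. This proves the second claim.

For the first, take $n=d+1$. By Lemma \ref{lem:large} we may assume that $K$ has characteristic $p$ with $0<p<d$. Then $p\not\equiv1\pmod d$, so two consecutive powers of $p$ cannot both be $1$ modulo $d$. Hence there is a power $Q$ of $p$ with $d^3\le Q<p^2d^3$ and $Q\not\equiv0,1\pmod d$. The least nonnegative residue $c$ of $-Q$ modulo $d$ satisfies $1\le c\le d-2$, and $Q\ge c(d^2-1)$. Theorem \ref{thm:grs} gives a very free curve of degree $\lceil Q/d\rceil\le p^2d^2<d^4$. For larger $n$, append zero coordinates.
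\end{IEEEproof}

\subsection{Divisible curves on complex Fano orbifolds}

Fix integers $k\ge3$ and $0\le g<h$, degrees $d_1,\dots,d_h\ge1$, and multiplicities $m_{g+1},\dots,m_h\ge2$. For forms $G_j$ of degree $d_j$ in $x_1,\dots,x_{k+g}$, put
\[
X=\{G_1=\dots=G_g=0\}\subseteq\PP^{k+g-1},\qquad D_j=X\cap\{G_j=0\}\quad(g<j\le h).
\]
For general complex forms, $X$ is smooth and irreducible of dimension $k-1$, and $\sum D_j$ has simple normal crossings. It is convenient to set $m_j=d_j$ for $j\le g$. By adjunction, $-(K_X+\Delta)$ is then $\kappa$ times the hyperplane class, where
\[
\kappa=k-\sum_{j=1}^hd_j\Big(1-\frac1{m_j}\Big).
\]

Let $N$ be a common multiple of the $m_j$ with $N\ge2m_j$ for all $j$. We look for $\bff\in S_N^{k+g}$ and $\bz=(z_j)_{j>g}$, with $z_j\in S_{Nd_j/m_j}$, such that
\begin{equation}\label{eq:sys}
G_j(\bff)=0\quad(j\le g),\qquad G_j(\bff)-z_j^{m_j}=0\quad(j>g).
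\end{equation}
The Jacobian matrix of these $h$ equations, evaluated at $(\bff,\bz)$, is a matrix of binary forms. For $a\in\{-2,0\}$ it defines a linear map
\[
J_a:\ S_{N+a}^{k+g}\oplus\bigoplus_{j>g}S_{Nd_j/m_j+a}\longrightarrow\bigoplus_{j=1}^hS_{Nd_j+a}.
\]
Call a solution of \eqref{eq:sys} \emph{good} if
\begin{itemize}
\item the coordinates of $\bff$ have no common zero on $\PP^1$;
\item the $z_j$ are nonzero and pairwise coprime;
\item $J_{-2}$ is surjective.
\end{itemize}
These are open conditions. They make sense for any forms $G_j$ over any field, even when $X$ or the $D_j$ are singular.

\begin{lem}\label{lem:lift}
Suppose that \eqref{eq:sys} has a good solution for one choice of $G_1,\dots,G_h$ over some algebraically closed field. Then, for general complex $G_1,\dots,G_h$, two general points of $X$ are joined by a divisible orbifold curve that avoids all $D_j\cap D_{j'}$ with $j\ne j'$.
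\end{lem}
\begin{IEEEproof}
Let $\mathcal A$ be the affine space over $\mathbb Z$ whose coordinates are the coefficients of the $G_j$. Equating coefficients in \eqref{eq:sys} defines a scheme of solutions over $\mathcal A$. Let $\mathcal M$ be its open subscheme of good solutions. At a point of $\mathcal M$, multiplication by $S_2$ shows that $J_0$ is surjective. But $J_0$ is the Jacobian of the coefficient equations with respect to the coefficients of $(\bff,\bz)$. So $\mathcal M\to\mathcal A$ is smooth, and its image is open. The image is nonempty by hypothesis, so it contains the generic point of $\mathcal A$, which has characteristic zero. Hence, for general complex $G_j$, the good solutions form a nonempty smooth scheme $M$. Its tangent space at each point is $\ker J_0$, and each of its points gives a curve of the required kind.

It remains to show that these curves pass through two general points. Let
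\[
Y=\{(x,z)\in\CC^{k+g}\times\CC^{h-g}:\ x\ne0,\ \ G_j(x)=0\ (j\le g),\ \ G_j(x)=z_j^{m_j}\ (j>g)\}.
\]
Since $X$ is smooth and $\sum D_j$ has simple normal crossings, these $h$ equations have independent differentials along $Y$. So $Y$ is smooth. It is a finite flat cover of the punctured cone over $X$, so $Y\to X$ is flat.

Evaluation at $(s,t)=(1,0)$ and $(0,1)$ gives a morphism $M\to Y\times Y$. We claim that its differential is surjective. Given tangent vectors to $Y$ at the two image points, choose $\eta$ in the source of $J_0$ that takes these two values. Then $J_0\eta$ vanishes at $(1,0)$ and $(0,1)$, so it is divisible by $st$. As $J_{-2}$ is surjective, $J_0\eta=st\,J_{-2}\eta'$ for some $\eta'$. The vector $\eta-st\,\eta'$ lies in $\ker J_0$ and has the prescribed values, which proves the claim. Thus $M\to X\times X$ is flat, and its image is a nonempty open set.
\end{IEEEproof}

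\begin{thm}\label{thm:orb}
Suppose that $\kappa>0$. For general complex $G_1,\dots,G_h$, two general points of $X$ are joined by a divisible orbifold curve that avoids all $D_j\cap D_{j'}$ with $j\ne j'$.
\end{thm}
\begin{IEEEproof}
By Lemma \ref{lem:lift}, it suffices to construct one good solution in positive characteristic. Put $n=\sum_{j=1}^hd_j$, and partition $\{1,\dots,n\}$ into sets $I_j$ of size $d_j$. By Dirichlet's theorem there is a prime $p>n$ such that $N=p+1$ is divisible by every $m_j$, and
\[
N\ge2\max_jm_j,\qquad N\kappa>n^2.
\]
Work over $K=\overline{\F}_p$. Choose distinct $\alpha_1,\dots,\alpha_n\in\F_p$, and define $L_i$ by \eqref{eq:L}. Put $e_i=N/m_j$ for $i\in I_j$. Then $2\le e_i\le N$ and $\sum_ie_i=(n-k+\kappa)N$, so Lemma \ref{lem:wr} applies.

Since $k\ge3$, we may take
\[
\bff_0=(s^{p+1},\ -s^pt-st^p,\ t^{p+1},\ 0,\dots,0)\in S_N^k.
\]
As in Theorem \ref{thm:grs}, the relation $\alpha_i^p=\alpha_i$ gives
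\[
L_i(\bff_0)=(s^p-\alpha_it^p)(s-\alpha_it)=\ell_i^N.
\]
For $1\le j\le h$ put
\[
P_j=\prod_{i\in I_j}L_i,\qquad z_j=\prod_{i\in I_j}\ell_i^{e_i},
\]
so that $P_j(\bff_0)=z_j^{m_j}$. For $j\le g$ the form $z_j$ has degree $N$. Set
\[
G_j=P_j-x_{k+j}^{d_j}\quad(j\le g),\qquad G_j=P_j\quad(j>g),\qquad\bff=(\bff_0,z_1,\dots,z_g).
\]
This is a solution of \eqref{eq:sys}, and it clearly satisfies the first two conditions for a good solution.

We now check that $J_{-2}$ is surjective. Write an element of its source as $(\phi,\omega_1,\dots,\omega_h)$, with $\phi\in S_{N-2}^k$ and $\omega_j\in S_{Nd_j/m_j-2}$. The $j$th component of its image, divided by $P_j(\bff_0)$, is
\begin{equation}\label{eq:lin}
\sum_{i\in I_j}\frac{L_i(\phi)}{\ell_i^N}-m_j\frac{\omega_j}{z_j}.
\end{equation}
Set $t=1$. The $j$th target space $S_{Nd_j-2}$, divided by $P_j(\bff_0)$, becomes the space $R_j$ of rational functions of $s$ that vanish at least twice at infinity and whose only poles are at the $\alpha_i$ with $i\in I_j$, of order at most $N$. Since $p\nmid m_j$, the last term of \eqref{eq:lin} ranges over the subspace $R_j'$ in which the pole at $\alpha_i$ has order at most $e_i$.

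Let $\rho_j\in R_j$ be given for each $j$, and expand it in partial fractions. The residues of $\rho_j$ add up to zero, so the sum of its terms with simple poles lies in $R_j'$. Collecting the other terms gives
\[
\rho_j\equiv\sum_{i\in I_j}\frac{\psi_i}{\ell_i^N}\pmod{R_j'},\qquad\psi_i\in S_{N-2}.
\]
By Lemma \ref{lem:wr} there is a single $\phi$ such that
\[
\frac{\psi_i}{\ell_i^N}=\frac{L_i(\phi)}{\ell_i^N}+\frac{\gamma_i}{\ell_i^{e_i}}\qquad(1\le i\le n),
\]
with $\gamma_i\in S_{e_i-2}$. For $i\in I_j$ the last fraction lies in $R_j'$. So we can choose each $\omega_j$ to make \eqref{eq:lin} equal to $\rho_j$. Hence $J_{-2}$ is surjective, and the solution is good.
\end{IEEEproof}

\begin{cor}\label{cor:hyp}
Let $k\ge3$, and let $D_1,\dots,D_h$ be hyperplanes in linearly general position in $\PP^{k-1}_{\CC}$, with $1\le h\le k+1$. If $\sum_j(1-1/m_j)<k$, then the conclusion of Theorem \ref{thm:orb} holds for this arrangement.
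\end{cor}
\begin{IEEEproof}
Any two such ordered arrangements are projectively equivalent. Apply Theorem \ref{thm:orb} with $g=0$ and all $d_j=1$.
\end{IEEEproof}

\begin{exm}{\rm
Let $n\ge4$, and let $m_1,\dots,m_n\ge2$ satisfy $\sum1/m_j>1$. Apply Corollary \ref{cor:hyp} to the coordinate hyperplanes of $\{y_1+\dots+y_n=0\}\cong\PP^{n-2}$. It follows that $z_1^{m_1}+\dots+z_n^{m_n}=0$ has solutions in pairwise coprime nonconstant complex binary forms, and that the curves $(z_1^{m_1}:\dots:z_n^{m_n})$ join two general points. This applies, for instance, to
\[
z_1^2+z_2^3+z_3^7+z_4^{43}+z_5^{1805}=0,
\]
where $\sum1/m_j$ exceeds $1$ by only $1/(1805\cdot1806)$.
}\end{exm}

\end{document}
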